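\documentclass[10pt,a4paper]{amsart}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,enumitem,fullpage}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\bK}{\mathbf{K}}
\newcommand{\bR}{\mathbf{R}}
\newcommand{\bB}{\mathbf{B}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\Per}{\operatorname{Per}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\li}{\operatorname{li}}
\newcommand{\LIM}{\operatorname{LIM}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\renewcommand{\phi}{\varphi}
\renewcommand{\le}{\leqslant}
\renewcommand{\ge}{\geqslant}

\newtheorem{lm}{Lemma}[section]
\newtheorem{prop}[lm]{Proposition}
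\newtheorem{cor}[lm]{Corollary}
\newtheorem{thm}[lm]{Theorem}
\theoremstyle{definition}
\newtheorem{rmq}[lm]{Remark}

\title[Dynamical determinants of Sinai billiard flows]{A zero-free strip for dynamical determinants of Sinai billiard flows and an application to exponential mixing}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
For every finite horizon Sinai billiard and every $0<t\le 1$, we show that the Euler product over closed orbits, weighted by the power $-t$ of their multipliers, extends to a half-plane in which it has a single, simple zero. We deduce exponential error terms for the weighted count of closed orbits and exponential mixing of the flow for the corresponding equilibrium states. We also justify the cycle expansions of the periodic Lorentz gas. The condition $t>0$ is necessary: there are smooth tables for which the unweighted count has no exponential error term.
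\end{abstract}

\maketitle

\section*{Introduction}

The purpose of this work is to carry the theory of dynamical determinants from smooth systems to Sinai billiards. Let us recall how these determinants are used. To a map $T$ and a weight $G$ one associates
\begin{equation}\label{det}
d(z,G)=\exp\Big(-\sum_{n\ge1}\frac{z^n}{n}\sum_{T^nx=x}\prod_{j=0}^{n-1}G(T^jx)\Big).
\end{equation}
Suppose that $d$ extends beyond its first zero $z_0$, that this zero is simple, and that $d$ depends regularly on $G$. Then the equilibrium state $\mu$ of $G$ is given by
\begin{equation}\label{average}
\int f\,\mathrm d\mu=\frac{\partial_u d(z_0,Ge^{uf})|_{u=0}}{z_0\,\partial_z d(z_0,G)},
\end{equation}
and one more derivative gives linear response. This idea of Cvitanovi\'c was made rigorous for expanding maps of the circle by Pollicott and Vytnova \cite{PV} in the analytic case and by J\'ez\'equel \cite{Je} in finite smoothness. Its best known physical application is the periodic Lorentz gas \cite{CEG}. That system is not covered by these works, nor by the theory of smooth hyperbolic flows \cite{PP,GLP}: the collision map is discontinuous and its derivative is unbounded.

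Consider a planar Sinai billiard with finite horizon. Let $c$ run over its primitive closed orbits without tangency, with length $\ell(c)$ and unstable multiplier of modulus $\Lambda_c$. Set
\[
\cD_t(s)=\prod_c\big(1-\Lambda_c^{-t}e^{-s\ell(c)}\big),\qquad P(t)=\sup_\nu\,\big(h(\nu)-t\chi(\nu)\big).
\]
Here $\nu$ runs over the flow-invariant probability measures carried by orbits without tangency, $h$ is the entropy and $\chi$ is the positive Lyapunov exponent. Our main result is Theorem \ref{main}. It implies the following for \emph{every} such table and every $t\in\left]0,t_0\right[$, where $t_0>1$ (Corollary \ref{geometric}).
\begin{enumerate}[label=\roman*.]
\item $\cD_t$ extends holomorphically to a half-plane $\Re s>P(t)-\epsilon$, where it has a simple zero at $P(t)$ and no other zero.
\item Closed orbits are counted with an exponential error:
\[
\sum_{\ell(c)\le L}\Lambda_c^{-t}=\li\big(e^{P(t)L}\big)+O\big(e^{(P(t)-\epsilon)L}\big)\quad(t<1),\qquad
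\sum_{\ell(c)\le L}\frac{\ell(c)}{\Lambda_c}=L+\mathrm{const}+O(e^{-\epsilon L}).
\]
\item The flow mixes exponentially fast for the unique measure $\nu_t$ that realizes $P(t)$.
\end{enumerate}
The last formula in ii is the sum rule of Hannay and Ozorio de Almeida \cite{HO}. We also prove \eqref{average} and the periodic orbit formula for the diffusion matrix (Corollary \ref{response}). Finally, Theorem \ref{counter} shows that ii is \emph{false} at $t=0$ for some $\cC^\infty$ tables.

For geodesic flows of negatively curved surfaces, results of this kind are due to Dolgopyat \cite{Do} and to Pollicott and Sharp \cite{PS}, and they include $t=0$. Stoyanov \cite{St} extended Dolgopyat's estimate to open billiards, which have no tangency on their trapped set. For Sinai billiard flows, exponential mixing of the Liouville measure $\nu_1$ is the theorem of Baladi, Demers and Liverani \cite{BDL}, which improved a stretched exponential bound of Chernov \cite{Ch}. Our proof does not use it. Baladi and Demers \cite{BD2} proved exponential mixing of the collision \emph{map} for the geometric potentials. The measure of maximal entropy is studied in \cite{BD1,BCD,CD}, and \cite{DL} is a recent survey. In the introduction of \cite{BD1}, Baladi and Demers say that they do not expect exponential rates at $t=0$ without further assumptions. Theorem \ref{counter} confirms this for the count of closed orbits. We know of no earlier zero-free strip for a Sinai billiard flow. We prove no error term at $t=0$, and our response formulae concern changes of the weight, not of the table.

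In \S\ref{s1} we code the billiard by a subshift and show that one half of a minimal forbidden word almost determines the other half. This is close in spirit to the pruning fronts of \cite{CGP} and to the subshifts of quasi-finite type of \cite{Bu}.

In \S\ref{s2} we introduce the weights and show that most orbit segments can be glued together.

In \S\ref{s3} we continue \eqref{det} by a cluster expansion, in the manner of Goulden and Jackson \cite{GJ}. In \S\ref{s4} we prove that its first zero is simple.

The main estimate is in \S\ref{s5}. We partition the periodic orbits into finite cubes $\{0,1\}^k$ and run Dolgopyat's argument on each cube. No Markov partition or anisotropic Banach space is needed.

In \S\ref{s6} we state and prove the main theorem, and \S\ref{s7} contains the counterexample.

The letters $C$ and $c$ also denote positive constants that may change from line to line.

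\section{Coding of the billiard map}\label{s1}

A table is the complement in $\R^2/\Z^2$ of finitely many disjoint closed convex scatterers, with $\cC^3$ boundaries of curvature $\cK>0$. We assume that every line meets the interior of a scatterer. Let $T$ be the collision map in the usual coordinates $(r,\phi)$, let $\tau$ be the free flight, and let $\Lambda=1+2\tau_{\min}\cK_{\min}$. An orbit is \emph{regular} if it has no tangential collision. Besides the formulae for the evolution of dispersing fronts, we use the following facts from \cite{CM}, and their analogues under the time reversal $\phi\mapsto-\phi$.
\begin{enumerate}[label=(B\arabic*)]
\item The entries of $-DT$ are positive, and $\|DT^nv\|\ge c\Lambda^n\|v\|$ if $v=(\mathrm dr,\mathrm d\phi)$ satisfies $\mathrm dr\,\mathrm d\phi\ge0$.
\item The points whose next collision is tangential form finitely many strictly decreasing smooth arcs, with finitely many intersections. Each arc is part of a strictly decreasing curve in this set that joins $\phi=\pi/2$ to $\phi=-\pi/2$. On each complementary component, $T$ extends to a homeomorphism of the closure onto its image.
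\item If $W$ is an unstable curve and $W'$ a stable curve, then for all large $n$ there is an orbit segment of $n$ steps without tangency from $W$ to $W'$.
\end{enumerate}
For (B1) and (B2), see \cite[Chapters 2 and 4]{CM}. Property (B3) is the standard consequence of \cite[Lemmas 7.87 and 7.90]{CM} and of the mixing of Liouville measure; see also \cite[\S5]{BD1} and \cite[\S5]{LOP}.

For each pair of regular periodic points and each large $n$, choose an orbit that goes in $n$ steps from the local unstable manifold of the first to the local stable manifold of the second. Mark on each scatterer a point that lies on none of these countably many orbits and on no regular periodic orbit. Cutting along the marked points turns the phase space into a disjoint union $M$ of closed rectangles. By (B1), only countably many regular orbits visit marked points twice. Hence an invariant probability measure carried by regular orbits does not charge the cuts.

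Let $(F_a)_{a\in A}$ be the finitely many components of the set of $\xi\in\operatorname{int}M$ such that $T\xi\in\operatorname{int}M$. Let $T_a$ be the extension of $T$ to $\overline{F_a}$. For a word $w=a_0\dots a_{n-1}$, set
\[
F_w=\bigcap_{j<n}T^{-j}F_{a_j},\qquad P_w=T^nF_w.
\]
These are the points with future $w$ and with past $w$. The word is \emph{admissible} if $F_w\neq\emptyset$. Let $(X,\sigma)$ be the subshift of $A^\Z$ defined by the admissible words. We write $x[p,q]=x_p\dots x_q$, and call $x[j-k,j+k]$ the \emph{window} of radius $k$ at $j$.

For $\xi,\eta$ in the same rectangle, let $[\xi,\eta]$ be the closed box with opposite corners $\xi$ and $\eta$. Write $\xi\le\eta$ if this inequality holds for both coordinates. An \emph{$s$-lens} is a non-empty connected open set that contains $[\xi,\eta]$ whenever it contains two points $\xi\le\eta$. A \emph{$u$-lens} is the mirror image of an $s$-lens. A $u$-lens $P$ is stable under coordinatewise maximum and minimum. Its upper and lower \emph{ends} are the sets $\{\zeta\in P:\zeta\ge\xi\}$ and $\{\zeta\in P:\zeta\le\xi\}$, for $\xi\in P$. The ends of an $s$-lens are defined by symmetry. Two upper ends always meet, and so do two lower ends. Therefore \emph{in a family of disjoint sets, at most two contain an end of a given lens}.

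\begin{lm}\label{lens}
\begin{enumerate}[label=\roman*.]
\item If $P$ is a lens and $\xi,\eta\in P$, then $P\cap[\xi,\eta]$ is connected. The intersection of a $u$-lens and an $s$-lens is connected.
\item Let $P\subseteq P'$ be $u$-lenses and $F\subseteq F'$ be $s$-lenses. Suppose that $P\cap F'\neq\emptyset$, $P'\cap F\neq\emptyset$ and $P\cap F=\emptyset$. Then $F'$ contains an end of $P$, or $P'$ contains an end of $F$.
\end{enumerate}
\end{lm}

\begin{proof}
For i, we may assume that $P$ is a $u$-lens and $\xi\le\eta$. Let $\zeta\in P$. Its nearest point in $[\xi,\eta]$ is one of $\zeta,\xi,\eta$, or lies in a box whose north-west and south-east corners are among these three points. So the projection maps $P$ onto $P\cap[\xi,\eta]$, which is thus connected. If $\xi,\eta$ lie in a $u$-lens and in an $s$-lens, one of the two contains $[\xi,\eta]$. This gives the second claim.

For ii, pick $\xi\in P\cap F'$. Suppose first that the intervals $r(P)$ and $r(F)$ meet. Above their intersection the vertical slices of $P$ and $F$ are disjoint intervals, whose order is constant by openness. By symmetry we may assume that $P$ is below $F$ and that $\sup r(P)\le\sup r(F)$. Then in a suitable upper end of $P$, every point $\zeta$ satisfies $\xi\le\zeta\le\eta$ for some $\eta\in F$. Hence this end lies in $F'$. If $r(P)$ and $r(F)$ are disjoint, we may assume by symmetry that $P$ is to the left of $F$ and that $\sup\phi(P)\le\sup\phi(F)$. The same conclusion follows.
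\end{proof}

\begin{lm}\label{cells}
The map $T$ reverses $\le$ on each $F_a$. If $w$ is admissible, $F_w$ is an $s$-lens and $P_w$ is a $u$-lens. If $u$ and $v$ have at least $k$ letters, then $\operatorname{diam}(P_u\cap F_v)\le C\Lambda^{-k}$.
\end{lm}

\begin{proof}
Let $\xi\le\eta$ in $F_a$. The box $[\xi,\eta]$ meets no singular arc: the curve given by (B2) would separate $\xi$ from $\eta$ in the universal cover of the uncut cylinder. On $F_a\cup[\xi,\eta]$, the function $r\circ T$ takes its values in a proper arc of one scatterer, and it is monotone on the box by (B1). So it avoids the marked point, and $[\xi,\eta]\subseteq F_a$. Now (B1) shows that $T$ reverses $\le$ on $F_a$.

By induction, $F_{av}=T_a^{-1}(P_a\cap F_v)$ has the box property, and it is connected by Lemma \ref{lens}. The case of $P_w$ is symmetric. If $\xi\le\eta$ lie in $F_v$, the segment between them is mapped by $T^k$ to a monotone curve, whose length is bounded. Hence $|\xi-\eta|\le C\Lambda^{-k}$. For incomparable points, use $P_u$.
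\end{proof}

For $x\in X$, the closures of the sets $P_{x[-k,-1]}\cap F_{x[0,k]}$ shrink to a point $\pi(x)$, and $\pi(\sigma x)=T_{x_0}\pi(x)$. Call $x$ \emph{regular} if $\pi(\sigma^jx)\in F_{x_j}$ for all $j$. The map $\pi$ identifies regular sequences with points whose orbit is regular and avoids the cuts. Let $\Per_n$ be the set of regular sequences fixed by $\sigma^n$.

Consider admissible words $uav$, where $a$ is a letter and $u,v$ have $k$ letters. Let $\cE_k$ be the set of those for which $\overline{P_u\cap F_{av}}$ meets $\partial F_a$. Let $\cB_k$ consist of $\cE_k$ and of the words for which one of $P_u$, $F_{av}$ contains an end of the other. A word is \emph{minimal forbidden} if it is not admissible but all its proper subwords are. Let $\cM_k$ be the set of words of length $2k+1$ that are minimal forbidden, or become so when the first letter is removed.

\begin{prop}\label{key}
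Let $z[p,q]$ be minimal forbidden and $p+2\le i\le i'\le q-1$. Then one of the following holds:
\begin{enumerate}[label=\roman*.]
\item $F_{z[i,q-1]}$ contains an end of $P_{z[p,i-1]}$;
\item $P_{z[p+1,i'-1]}$ contains an end of $F_{z[i',q]}$;
\item for some $j\in[i,i'-1]$, we have $z[j-k,j+k]\in\cE_k$ whenever $[j-k,j+k]\subseteq[p,q-1]$.
\end{enumerate}
\end{prop}

\begin{proof}
Suppose that i and ii fail. By Lemma \ref{lens}, statement i holds with $i'$ in place of $i$. So there is $j\in[i,i'-1]$ such that it holds at $j+1$ and fails at $j$. Write $a=z_j$, $P=P_{z[p,j-1]}$ and $F=F_{z[j,q-1]}$. Since $P_{z[p,j]}=T(P\cap F_a)$ and $T$ reverses $\le$ on $F_a$, there is an end $E$ of $P$ such that $\emptyset\neq E\cap F_a\subseteq F$. The set $E$ is connected by Lemma \ref{lens}. It is not contained in $F$, hence not in $F_a$. So the closure of $E\cap F_a\subseteq P\cap F$ meets $\partial F_a$, which gives iii.
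\end{proof}

\begin{cor}\label{closing}
Let $k\ge2$. If all windows of radius $k$ of $z\in A^\Z$ are admissible and outside $\cB_k$, then $z$ is a regular element of $X$.
\end{cor}

\begin{proof}
A minimal forbidden subword $z[p,q]$ would satisfy $q-p>2k$ and contradict Proposition \ref{key} with $i=p+k$ and $i'=q-k$. Regularity holds because no window lies in $\cE_k$.
\end{proof}

\begin{lm}\label{thin}
There is $C$ such that each $\cB_k\cup\cM_k$ splits into two sets with the following property. At most $C$ words of the first set share their first $k$ letters, and at most $C$ words of the second set share their last $k$ letters.
\end{lm}

\begin{proof}
The sets $F_w$ for words of a given length are disjoint, and so are the $P_w$. This settles the case of $\cB_k\setminus\cE_k$, and that of $\cM_k$ by Proposition \ref{key} with $i=i'$ in the middle.

For $\cE_k$, cut $\partial F_a$ into finitely many compact arcs $\Gamma$ such that $\Gamma$ is strictly decreasing or lies in a side of $M$, and $T_a\Gamma$ is strictly increasing or lies in a side of $M$. Fix $\Gamma$ and orient it. Set $I_u=\Gamma\cap\overline{P_u}$ and $I'_v=\Gamma\cap T_a^{-1}\overline{F_v}$. If $\xi\in\Gamma$ is strictly between two points of $I_u$, the box property shows that $P_u$ contains all points of $\operatorname{int}M$ near $\xi$. (If $\Gamma$ lies in a side, fix a point of $P_u$ near one of the two points and let another tend to the other.) So $I_u$ is an interval, and its inner points lie in no other $I_{\tilde u}$. The same holds for the $I'_v$.

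Let $\xi\in\Gamma$ be a limit of points $\eta_i\in P_u\cap F_{av}$, so that $\xi\in I_u\cap I'_v$. We show that one of $u,v$ determines the other up to boundedly many choices.

If $\xi$ is inner to both intervals, one of them contains an initial segment of the other, and is determined by it. If $\xi$ is an endpoint of one interval and inner to the other, it determines the latter. If $\xi$ is an endpoint of both, we may assume that the $\eta_i$ lie in one open quadrant at $\xi$. By the box property, two disjoint $s$-lenses cannot both accumulate at $\xi$ from the north-east quadrant, nor from the south-west one. In these cases $\xi$ and the quadrant determine $v$. In the other two cases they determine $u$.
\end{proof}

\section{Weights and gluing of orbits}\label{s2}

Fix $\theta\in[\Lambda^{-1},1[$. Let $\cC_\theta$ be the Banach space of functions $f$ on $X$ such that $|f(x)-f(y)|\le C\theta^k$ when $x[-k,k]=y[-k,k]$. By Lemma \ref{cells} it contains $\tau$, $\cK$ and $\cos\phi$. The unstable expansion in the metric $\cos\phi\,|\mathrm dr|$ is
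\[
J=1+\tau\Big(\frac{2\cK}{\cos\phi}+\mathsf b\Big)\ge\Lambda,\qquad\text{where}\qquad \mathsf b\circ\sigma=\Big(\tau+\frac{\cos\phi}{2\cK+\mathsf b\cos\phi}\Big)^{-1}.
\]
Here $\mathsf b\in[0,1/\tau_{\min}]$ is the curvature of the incoming unstable front. The recursion contracts $\mathsf b$ by $\Lambda^{-2}$, so $\mathsf b$ and $\log(J\cos\phi)$ belong to $\cC_\theta$. Given $t\ge0$, we take $\theta$ close enough to $1$ that $J^{-t}\in\cC_\theta$. The product of $J$ along a closed orbit $c$ is $\Lambda_c$.

For $G\in\cC_\theta$, write $G^{(n)}=\prod_{j<n}G\circ\sigma^j$. If $w$ has $n$ letters, let $G[w]$ be the supremum of $|G^{(n)}|$ on $\{x[0,n-1]=w\}$. Set
\[
S_n(G)=\sum_{w\in A^n}G[w],\quad\lambda(G)=\lim S_n(G)^{1/n},\quad\lambda_\infty(G)=\lim\|G^{(n)}\|_\infty^{1/n},\quad Z_n(G)=\sum_{x\in\Per_n}G^{(n)}(x).
\]
Both limits are infima, by submultiplicativity. The determinant \eqref{det} is $d(z,G)=\exp(-\sum Z_n(G)z^n/n)$. We write $\tau_n=\sum_{j<n}\tau\circ\sigma^j$.

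\begin{lm}\label{count}
Let $H\ge0$ be a function on $A^\Z$ such that $S_n(H)\le C_0\beta^n$ and $\|H^{(n)}\|_\infty\le C_0(\gamma\beta)^n$ for all $n\ge0$. Consider $l$ disjoint windows in $\Z/n\Z$, with centres $j_i$ and radii $k_i$. Then
\[
\sum_{\sigma^nz=z}\ \prod_{i=1}^l\Big(\gamma^{k_i}+\one_{\cB_{k_i}\cup\cM_{k_i}}\big(z[j_i-k_i,j_i+k_i]\big)\Big)\prod_{j\notin\{j_i\}}H(\sigma^jz)\le C_1^{l+1}\beta^n\gamma^{k_1+\dots+k_l},
\]
where $C_1$ depends only on $C_0$, $\beta$ and the coding. The same holds for the sum over words of length $n$, taking the supremum over the remaining letters.
\end{lm}

\begin{proof}
Bound the product of $H$ over each half-window, and over each gap between windows, by the corresponding $H[w]$. The sum then factorizes. A gap of length $g$ gives $S_g(H)$. By Lemma \ref{thin}, a window of radius $k$ gives at most $C\gamma^kS_k(H)^2+CS_k(H)\|H^{(k)}\|_\infty$.
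\end{proof}

We shall combine this with Vitali's lemma: a finite family of arcs has a disjoint subfamily whose total length is at least a third of the length of the union.

A \emph{hyperbolic weight} is a function
\[
G=J^{-t}e^\psi,\qquad t\ge0,\quad\psi\in\cC_\theta\text{ real},\qquad\text{such that}\quad\lambda_\infty(G)<\lambda(G)=1.
\]
Fix one for the rest of this section, and set $\mu_n=\sum_{x\in\Per_n}G^{(n)}(x)\delta_x$. Fix $\gamma\in\left]\lambda_\infty(G),1\right[$, with $\gamma\ge\theta^{t/2}$ if $t>0$.

A window $uav$ of radius $k$ is a \emph{flaw} if it lies in $\cE_k$, or if $t>0$ and the infimum of $\cos\phi$ on $P_u\cap F_{av}$ is at most $\theta^{k/2}$. The concentric subwindows of a flaw are flaws. If $x$ and $y$ have the same window of radius $k$ at $0$, and it is not a flaw, then
\begin{equation}\label{dist}
|\log G(x)-\log G(y)|\le C\theta^{k/2}.
\end{equation}
The same holds for $\log J$ if $t>0$. For $m\ge2$, let
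\[
Y_m=\{x\in X:\text{for all }j\in\Z,\text{ the window of radius }m+|j|\text{ at }j\text{ is not a flaw}\}.
\]
This is a compact set of regular sequences.

\begin{lm}\label{tight}
Suppose that $S_n(G)\le C\beta^n$ with $\beta\ge1$, and let $0<\epsilon<1$. If $m$ is large enough, then for all $B\ge1$ and $B\le n\le n'$,
\[
\mu_{n'}\big\{x:\sigma^ix\notin Y_m\text{ for more than }\epsilon n/B\text{ of the }i\in B\Z\cap[0,n[\,\big\}\le C\beta^{n'}\gamma^{\epsilon n/(20B)}.
\]
\end{lm}

\begin{proof}
On a flaw of radius $k$ outside $\cE_k$ we have $G\le C\gamma^k$. By Lemma \ref{count} with $H=G\one_X$, prescribed disjoint windows are all flaws on a set of measure at most $C\beta^{n'}\prod_i(C\gamma^{k_i})$. If $\sigma^ix\notin Y_m$, then $i$ is covered by a flaw of radius at least $m$.

Suppose that one of these flaws has radius at least $n/6$. Let $e$ be the distance in $\Z/n'\Z$ from its centre to $[0,n[$. Shrink its radius to $\lfloor\max(n/6,e/2)\rfloor$ and sum over the centre. This case has measure at most $C\beta^{n'}n\gamma^{n/6}$.

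Otherwise, Vitali's lemma gives disjoint flaws, each covering a point of $B\Z\cap[0,n[$, with $k_i\ge m$ and $\sum k_i\ge\epsilon n/(9B)$. The sum over all such families is at most
\[
C\beta^{n'}\gamma^{\epsilon n/(18B)}\Big(1+\sum_{k\ge m}C(2k+1)\gamma^{k/2}\Big)^{2n/B}.
\]
This has the required size when $m$ is large.
\end{proof}

Call $x\in X$ \emph{tame} if its flaws have bounded radii. Then the distance from $\pi(\sigma^jx)$ to $\partial F_{x_j}$ is bounded below. By compactness, a sequence is tame if the closure of its orbit consists of regular sequences.

\begin{lm}\label{ends}
Let $x\in Y_m$ be tame and $n\ge1$. Then $F_{x[0,m]}$ contains no end of $P_{x[-n,-1]}$, and $P_{x[-m,-1]}$ contains no end of $F_{x[0,n]}$.
\end{lm}

\begin{proof}
We prove the first claim; the second is symmetric. By the box property, it is enough to find points $\eta_-\le\pi(x)\le\eta_+$ in $P_{x[-n,-1]}\setminus F_{x[0,m]}$. We may take $n$ as large as we wish.

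Start from $\pi(\sigma^{-n}x)$ in one of the directions $\pm(1,1)$, and let $W$ be the maximal segment contained in $F_{x[-n,-1]}$. For some $j\in[1,n]$, the far endpoint of $T^{n-j}W$ lies in $\partial F_{x_{-j}}$. This curve has length at most $C\Lambda^{-j}$, so tameness bounds $j$ independently of $n$. We may thus assume $n\ge2j+m$. If $T^nW$ were contained in $F_{x[0,m]}$, the word $x[-2j-m,m]$ would lie in $\cE_{m+j}$, contrary to $x\in Y_m$. The two directions give the two points.
\end{proof}

A \emph{piece} is a pair $(x,n)$ such that $x$ is tame and $x,\sigma^nx\in Y_m$.

\begin{lm}\label{glue}
Let $m'\ge m$, and let $(x^i,n_i)_{i\in\Z}$ be pieces of bounded lengths $n_i>m'$. Suppose that $\sigma^{n_i}x^i$ and $x^{i+1}$ agree on $[-m',m']$. Let $z$ be the concatenation of the words $x^i[0,n_i-1]$, the $i$th one starting at time $j_i$. Then $z$ is a tame element of $X$, each $\sigma^{j_i}z$ lies in $Y_m$, and
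\[
\big|\log G^{(n_i)}(\sigma^{j_i}z)-\log G^{(n_i)}(x^i)\big|\le C\theta^{m'/2}.
\]
\end{lm}

\begin{proof}
On $[j_i-m',j_{i+1}+m']$, the sequence $z$ agrees with a shift of $x^i$. In particular, if $j$ is at distance $e$ from the nearest junction $j_i$, the window of radius $m+e$ at $j$ is admissible and is not a flaw. In view of \eqref{dist}, it only remains to show that $z\in X$.

Suppose that $z[p,q]$ is minimal forbidden. Let $k$ be the first junction with $k\ge p+m'$. Then $z[p,k+m']$ is a subword of one $x^i$, so $q>k+m'$. Let $k'\ge k$ be the last junction with $k'<q-m'$. Then $z[k'-m',q]$ is a subword of one $x^i$, so $p<k'-m'$. Apply Proposition \ref{key} at the times $k$ and $k'$. Its first two alternatives contradict Lemma \ref{ends}, and the third contradicts the previous paragraph.
\end{proof}

\section{Cluster expansion of the determinant}\label{s3}

In this section we express periodic orbit sums through finite matrices. We let the weight depend on time, which will allow us to treat correlations as well.

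Fix $\bar G\ge0$ in $\cC_\theta$ and $C_0>0$. Let $(G_j)_{j\in\Z}$ be any sequence in $\cC_\theta$ with $|G_j|\le\bar G$ and $\|G_j\|_{\cC_\theta}\le C_0$. Fix numbers $\beta,\gamma,\rho$ such that
\begin{equation}\label{rates}
\beta>\lambda(\bar G),\qquad\theta\le\gamma<1,\qquad\gamma\beta>\lambda_\infty(\bar G),\qquad\rho>\beta\gamma^{1/6}.
\end{equation}

Choose for each admissible window at $0$ an element of $X$ that extends it. For $z\in A^\Z$, let $z^{[k]}$ be the element chosen for the largest admissible $z[-l,l]$ with $l\le k$. Let $N$ be a large integer. For $k\ge N$, let $\chi_k(z)=1$ if $z[-N,N]$ is admissible and $z[-l,l]\notin\cM_l$ for $N<l\le k$, and $\chi_k(z)=0$ otherwise. Set
\[
G_{j,k}(z)=\chi_k(z)\big(G_j(z^{[k]})+C_0\theta^k\big),\qquad\Delta_{j,N}=G_{j,N},\qquad\Delta_{j,k}=G_{j,k}-G_{j,k-1}\quad(k>N).
\]
These functions depend only on $z[-k,k]$. The sequence $\chi_k(z)$ drops from $1$ to $0$ at most once. Hence for $k>N$ and every finite set $S$ of radii,
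\begin{equation}\label{delta}
|\Delta_{j,k}|\le C(\theta^k+\one_{\cM_k}),\qquad\Big|\sum_{k\in S}\Delta_{j,k}(z)\Big|\le H(z):=\chi_N(z)\big(\bar G(z^{[N]})+C\theta^N\big).
\end{equation}
We take $C$ large enough that $\bar G\le H$ on $X$. Choose $n_0$ such that $S_{n_0}(\bar G)<\beta^{n_0}$ and $\|\bar G^{(n_0)}\|_\infty<(\gamma\beta)^{n_0}$. These inequalities also hold for $H$ when $N$ is large. So Lemma \ref{count} applies to $H$, with constants independent of $N$.

A \emph{configuration} assigns a radius $k_j\ge N$ to each position $j$. The intervals $[j-k_j,j+k_j]$ with $k_j>N$ are its \emph{long windows}. A \emph{bond} is a pair of consecutive positions, and it is \emph{covered} if some long window contains it. A \emph{cluster} on an interval $I=[p,q[$ is a configuration on $I$ whose long windows lie in $I$ and cover all the bonds of $I$. Define a matrix indexed by $A^{2N}$ by
\[
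\bK(I)_{u,v}=\sum_z\ \sum_{\text{clusters}}\ \prod_{j\in I}\Delta_{j,k_j}(\sigma^jz),
\]
where $z$ runs over the words on $[p-N,q+N[$ that begin with $u$ and end with $v$.

\begin{prop}\label{cluster}
If $N$ is large enough, then $\|\bK(I)\|\le C\rho^{|I|}$. If moreover $(G_j)$ is $n$-periodic, then
\begin{equation}\label{expansion}
\sum_{x\in\Per_n}\prod_{j=0}^{n-1}G_j(\sigma^jx)=\sum\tr\big(\bK(I_1)\cdots\bK(I_l)\big)+O(\rho^n),
\end{equation}
where the sum is over the ways to cut $\Z/n\Z$ at $l\ge1$ bonds into consecutive intervals. The integer $N$ and the constants do not depend on $(G_j)$.
\end{prop}

\begin{proof}
Let $|I|=n\ge2$. From each cluster, select long windows as follows. Take the first bond not covered by the windows already selected. Among the long windows that cover it, select the one that reaches farthest to the right, and the longest in case of a tie. Repeat until all bonds are covered.

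The selected windows of odd rank are disjoint, and so are those of even rank. As they are longer than $2N$, there are at most $e^{\epsilon_Nn}$ possible lists, where $\epsilon_N\to0$ as $N\to\infty$. A configuration yields a given list exactly when it contains the list and none of its other windows is preferred at some step. This is a separate condition on each remaining $k_j$. So we may sum over these radii independently, and bound each sum by $H$ using \eqref{delta}.

By Vitali's lemma, the list contains $l\le n/(2N)$ disjoint windows of total length at least $n/3$. Use the first bound in \eqref{delta} for these, and the second for the other windows of the list. Lemma \ref{count} gives
\[
\|\bK(I)\|\le C_Ne^{\epsilon_Nn}C^{n/N}\beta^n\gamma^{n/6},
\]
with $C$ independent of $N$. This is $O(\rho^n)$ if $N$ is large.

For \eqref{expansion} we may assume that $k=\lfloor(n-1)/2\rfloor>N$. Compare the left-hand side with
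\[
\sum_{z\in A^\Z,\ \sigma^nz=z}\ \prod_{j=0}^{n-1}G_{j,k}(\sigma^jz).
\]
In a non-zero term, all windows of radius $k$ are admissible. By Corollary \ref{closing}, either $z\in\Per_n$ or one of these windows lies in $\cB_k$. On $X$ we have $G_{j,k}=G_j+O(\theta^k)$. So the two sums differ by $O(n\beta^n\gamma^k)$, by Lemma \ref{count}.

Now expand each $G_{j,k}$ into the $\Delta_{j,k_j}$. The configurations that leave some bond uncovered split into clusters and give the traces in \eqref{expansion}. Those that cover all bonds contribute $O(\rho^n)$, by the selection argument above carried out once around the circle from a fixed bond.
\end{proof}

When $G_j=G$ for all $j$, write $\bK(z)=\sum_{n\ge1}z^n\bK([0,n[)$ and $(1-\bK(z))^{-1}=\sum_n z^n\bR_n$.

\begin{cor}\label{holo}
Suppose that $\lambda_\infty(G_0)<\lambda(G_0)=1$. There is $\rho<1$ such that $d(z,G)$ is holomorphic in $(z,G)$ for $|z|<1/\rho$ and for $G\in\cC_\theta$ with $|G|$ uniformly close enough to $|G_0|$. For $G$ in a bounded part of this set, $d(z,G)$ is the product of $\det(1-\bK(z))$ and a holomorphic function without zeros.
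\end{cor}

\begin{proof}
We can satisfy \eqref{rates} for $|G_0|$ with $\rho<1$. The conditions can be checked at a finite time $n_0$, so they also hold for $\bar G=|G_0|+\eta$ with $\eta>0$ small. Multiply \eqref{expansion} by $z^n/n$ and sum over $n$. The traces give $\sum_l\tr\bK(z)^l/l=-\log\det(1-\bK(z))$, and the remainder converges for $|z|<1/\rho$. All terms are polynomials in $G$, and the bounds are uniform.
\end{proof}

The entries of $\bR_n$ are sums over words of $\prod_{j<n}G_{j,k_j}\circ\sigma^j$, with $k_j=\max(N,\min(j,n-1-j))$. If $G\ge0$, these factors are non-negative and dominate $G$ on $X$. Hence
\begin{equation}\label{dominate}
S_n(G)\le C\|\bR_n\|.
\end{equation}

\section{The leading zero}\label{s4}

\begin{prop}\label{simple}
Let $G$ be a hyperbolic weight. The only zero of $d(\cdot,G)$ in the closed unit disc is a simple zero at $1$. We have $Z_n(G)\to1$ and $\sup_nS_n(G)<\infty$, and $\bR_n$ converges exponentially fast to a matrix $\Pi$ of rank one. Moreover $\epsilon_m:=\limsup_n\mu_n(X\setminus Y_m)$ tends to $0$.
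\end{prop}

\begin{proof}
There is no zero in the open disc, since $Z_n\le S_n$. There is one on the circle, by \eqref{dominate} and $S_n\ge1$. Hence $Z_n=\omega_1^n+\dots+\omega_l^n+o(1)$, with $l\ge1$ and $|\omega_i|=1$. In particular $Z_n$ is bounded. Lemma \ref{tight}, with $B=1$, $n'=n$ and $\beta$ close to $1$, then shows that $\epsilon_m\to0$.

Let $\LIM$ be a limit of Ces\`aro means along a free ultrafilter. Then $\LIM Z_n^2\ge l$. The formula $\nu(U)=\LIM\mu_n(U)$, for clopen $U$, defines an invariant measure. Its mass $\LIM Z_n$ is an integer, and it is positive because $Z_n\ge0$ is bounded and $\LIM Z_n^2>0$. So $\nu(X)\ge1$.

\emph{The measure $\nu$ is weakly mixing.} Let $y,y'\in Y_m$ be periodic. Take the heteroclinic orbits from $y$ to $y'$ chosen in \S\ref{s1}, and prolong them by many periods at both ends. They are tame, so only finitely many conditions in the definition of $Y_m$ need to be checked. For every large $k$ we obtain a piece of length $k$ whose initial and final windows of radius $m$ are those of $y$ and $y'$. Fix one $k$, and one such piece for each pair of windows that occurs.

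Given $x\in\Per_n\cap Y_m$ and $x'\in\Per_{n'}\cap Y_m$, glue them cyclically with two connecting pieces. This map is injective. Let $U$ and $U'$ be clopen sets that depend on negative and on non-negative coordinates respectively. For large $n,n'$, Lemma \ref{glue} gives
\[
\mu_{n+n'+2k}(U\cap\sigma^{-k}U')\ge c_m\,\mu_n(U\cap Y_m)\,\mu_{n'}(U'\cap Y_m).
\]
Apply $\LIM$ in $n'$ and then in $n$. By invariance and approximation, for all Borel sets $U,U'$,
\[
\liminf_{j\to\infty}\nu(U\cap\sigma^{-j}U')\ge c_m(\nu(U)-\epsilon_m)_+(\nu(U')-\epsilon_m)_+.
\]
So the left-hand side is positive for all sets of positive measure. This excludes non-constant eigenfunctions.

\emph{We have $l=1$.} Let $\delta>0$ be small. Choose $m$ with $\epsilon_m\le\delta^2$, and then a large $m'$. Let $U$ be a cylinder on $[-m',m']$. Gluing two periodic points of $U\cap Y_m$ directly gives, for $n,n'>m'$,
\[
\mu_n(U\cap Y_m)\,\mu_{n'}(U\cap Y_m)\le(1+\delta)\,\mu_{n+n'}(U\cap\sigma^{-n}U).
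\]
Call $U$ good if $\LIM\mu_{n'}(U\cap Y_m)\ge(1-\delta)\nu(U)>0$. The other cylinders have total $\nu$-measure at most $\delta$. For good $U$, applying $\LIM$ in $n'$ gives
\[
\mu_n(U\cap Y_m)\le\frac{1+\delta}{1-\delta}\,\frac{\nu(U\cap\sigma^{-n}U)}{\nu(U)}.
\]
By weak mixing, the last ratio tends in density to $\nu(U)/\nu(X)$. Summing over $U$, we get $\LIM(Z_n-1)_+=O(\delta)$. As $\delta$ is arbitrary, $\LIM Z_n^2\le1$. So $l=1$, and $\omega_1=1$ because $\nu(X)\ge1$.

Thus $\det(1-\bK(z))$ has a simple zero at $1$ and no other zero in a slightly larger disc. The claims on $\bR_n$ follow, and \eqref{dominate} bounds $S_n$.
\end{proof}

For continuous $G\ge0$, the number $\log\lambda(G)$ is the maximum of $h(\nu)+\int\log G\,\mathrm d\nu$ over invariant probability measures on $X$. This is the usual variational principle if $G>0$. It extends to $G\ge0$ by a decreasing limit, since entropy is upper semicontinuous on a subshift. A maximizing measure is an \emph{equilibrium state}.

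\begin{cor}\label{equilibrium}
A hyperbolic weight has a unique equilibrium state $\mu$. It is the limit of the $\mu_n$, it is ergodic and carried by regular sequences, and it satisfies \eqref{average} with $z_0=1$ for all $f\in\cC_\theta$.
\end{cor}

\begin{proof}
Let $f\in\cC_\theta$ be real. For small complex $u$, the function $d(\cdot,Ge^{uf})$ has a single zero $z(u)$ in a disc of radius larger than $1$. Hence $Z_n(Ge^{uf})=z(u)^{-n}+O(e^{-cn})$, uniformly in $u$. Differentiating at $u=0$ gives $\mu_n(f)\to-z'(0)$. For real $u$ we have $1/z(u)=\lambda(Ge^{uf})$, by Proposition \ref{simple} applied to a multiple of $Ge^{uf}$. So any equilibrium state $\mu$ satisfies $-\log z(u)\ge u\mu(f)$, with equality at $u=0$. Thus $\mu(f)=-z'(0)$. This proves uniqueness, convergence and \eqref{average}. Ergodicity was shown above, and $\mu(Y_m)\ge1-\epsilon_m$ because $Y_m$ is closed.
\end{proof}

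\section{Cancellation at high frequency}\label{s5}

The goal of this section is the following estimate. It is the only step that requires $t>0$.

\begin{prop}\label{high}
Let $G$ be a hyperbolic weight with $t>0$. There are $\epsilon,b_0,C>0$ such that, if $|\Re s|\le\epsilon$ and $|\Im s|\ge b_0$, then for all $n\le n'$ and $f,g\in\cC_\theta$,
\[
\Big|\int f\cdot g\circ\sigma^n\,e^{-s\tau_n}\,\mathrm d\mu_{n'}\Big|\le C|\Im s|\,e^{-\epsilon n}\|f\|_{\cC_\theta}\|g\|_{\cC_\theta}.
\]
\end{prop}

Write $b=\Im s$ and assume $|\Re s|\le1$. We may also assume that $n\ge C_*\log|b|$, with $C_*$ as large as we like, since otherwise the bound is trivial for small $\epsilon$.

Fix $m$ and $B>4m$. A \emph{tile} is a word $x[-m,B+m]$, where $(x,B)$ is a piece. Group the tiles according to their first and last $2m+1$ letters, and pair them off within each group. At most $|A|^{4m+2}$ tiles remain unpaired.

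A \emph{cell} is an interval $[i,i+B[\ \subseteq[n/3,2n/3[$ with $i\in B\Z$. It is a \emph{site} of $x\in\Per_{n'}$ if $\sigma^ix$ and $\sigma^{i+B}x$ lie in $Y_m$ and the tile $x[i-m,i+B+m]$ is paired. To \emph{flip} the site is to replace this tile by its partner, in every period. This does not change the letters of the other tiles.

Cut $x$ at all the endpoints $i$ of cells such that $\sigma^ix\in Y_m$, and at their translates by multiples of $n'$. Lemma \ref{glue} shows that the flipped sequence $x'$ lies in $\Per_{n'}$ and that $\sigma^ix'\in Y_m$ for these $i$. So the sites of $x$ are sites of $x'$, and conversely by symmetry. Therefore $\Per_{n'}$ is partitioned into \emph{cubes} $\{0,1\}^k$, where $k$ is the number of sites.

\begin{lm}\label{sites}
Let $\epsilon_0=(\log\Lambda)/100$. One can choose $m$ and $B$, with $B\log\Lambda\ge1$, so that the following holds outside a set of $\mu_{n'}$-measure $Ce^{-cn}$. There are at least $n/(4B)$ sites, and the sum of $\log J(\sigma^jx)$ over the cells that are not sites is at most $\epsilon_0n$.
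\end{lm}

\begin{proof}
Let $0<\epsilon_1<1/50$. Since $S_n(G)$ is bounded, Lemma \ref{tight} applies with $\beta=1$. It gives $m$ such that, for any $B$, at most $2\epsilon_1n/B$ cells have an endpoint outside $Y_m$, except on an exponentially small set.

We bound the other exceptional sets by choosing a set of cells, in at most $2^{n/B}$ ways, and factorizing as in Lemma \ref{count}. For large $B$, the set where at least $\epsilon_1n/B$ cells carry an unpaired tile has measure at most $C^{n/B}(|A|^{4m+2}\gamma^B)^{\epsilon_1n/B}$. Since $GJ^t$ is bounded, the set where $\log J$ sums to more than $\epsilon_0n$ over some family of at most $3\epsilon_1n/B$ cells has measure at most $C^{n/B+\epsilon_1n}e^{-t\epsilon_0n}$. Here $C$ does not depend on $\epsilon_1$, $m$ or $B$. It remains to take $\epsilon_1$ small and then $B$ large.
\end{proof}

From now on $m$ and $B$ are fixed. Consider a cube that contains a point $x$ with the properties of Lemma \ref{sites}, and let its sites begin at $i_1<\dots<i_k$. For $\omega\in\{0,1\}^k$, let $x_\omega$ be the sequence obtained from $x$ by flipping the sites with $\omega_p=1$ \emph{in the period $[0,n'[$ only}. By Lemma \ref{glue}, it is tame and its shifts by the endpoints of the sites lie in $Y_m$. Set
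\[
\ell(\omega)=\sum_{j\in\Z}\big(\tau(\sigma^jx_\omega)-\tau(\sigma^jx)\big),\qquad H(\omega)=\sum_{j\in\Z}\log\frac{G(\sigma^jx_\omega)}{G(\sigma^jx)}-\ell(\omega)\Re s.
\]
Let $\partial_p$ denote the difference between the values at $\omega_p=1$ and at $\omega_p=0$. We measure time by the expansion
\[
u_p(\omega)=\sum_{0\le j<i_p}\log J(\sigma^jx_\omega),\qquad\text{so that}\quad u_{p+1}-u_p\ge B\log\Lambda.
\]
For $p<q$, let $U_{pq}(\omega)$ be the value of $u_q-u_p$ after the coordinates outside $]p,q[$ are set to $0$. The \emph{gaps} $g_q=U_{q-1,q}$ do not depend on $\omega$.

\begin{lm}\label{phase}
Let $\kappa=\theta^{1/4}$. There is $C_0\ge1$, independent of $n$, $n'$, $s$ and the cube, with the following properties.
\begin{enumerate}[label=\roman*.]
\item We have $|\partial_pH|\le C_0$ and $|U_{pq}-(u_q-u_p)|\le C_0$, and $\log J$ sums to at most $C_0$ over a site.
\item If $p<q$ and $\omega,\omega'$ agree before $q$, then
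\[
|\partial_pH(\omega)-\partial_pH(\omega')|\le C_0\kappa^{q-p},\qquad|\partial_p\ell(\omega)-\partial_p\ell(\omega')|\le C_0e^{-U_{pq}}.
\]
\item If moreover $\omega_q\neq\omega'_q$ and $q-p\ge C_0$, then $|\partial_p\ell(\omega)-\partial_p\ell(\omega')|\ge C_0^{-1}e^{-U_{pq}}$.
\end{enumerate}
\end{lm}

\begin{proof}
Inside a site, $\cos\phi\ge\theta^{(m+B)/2}$. By \eqref{dist}, flipping sites at distance at least $e$ from a position changes $\log G$, $\log J$ and $\tau$ there by $O(\theta^{e/2})$. This gives i. It also gives the first bound in ii: at each position, group the four terms so as to use the more distant of the two changes.

Now let $\omega\neq\omega'$. Take $i_p+B$ as the origin of time and set $N=i_q-i_p-B$. The mixed difference of $\ell$ involves four points $\xi_{ij}\in\pi(Y_m)$. The index $i$ is the value of the $p$th coordinate and determines the past. The index $j\in\{0,1\}$ stands for $\omega$ or $\omega'$ and determines the future. The four points share their letters $y[-m,N+m]$, so they lie in $\Omega=P_{y[-m,-1]}\cap F_{y[0,N+m]}$.

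On $\Omega$ and on $T^N\Omega$ we have $\cos\phi\ge\theta^{m/2}$. We claim that
\begin{equation}\label{vertical}
C^{-1}e^{U_{pq}}\le\|DT^N\partial_\phi\|\le Ce^{U_{pq}}\quad\text{on }\Omega.
\end{equation}
Indeed, by \eqref{dist}, $J^{(N)}$ is comparable to $e^{U_{pq}}$ at the regular points of $\Omega$, which are dense. Moreover, any two dispersing fronts along one orbit expand comparably, because their curvatures converge exponentially fast. The vertical slices of $\Omega$ are intervals with monotone images under $T^N$. So \eqref{vertical} shows that $\Omega$ has area at most $Ce^{-U_{pq}}$.

The points $\xi_{0j}$ and $\xi_{1j}$ are joined by an arc $W_j$ of stable manifold with the same future as theirs. To see this, note that their $l$th images are exponentially close and that their orbits are tame. For large $l$ these images are therefore joined by a short stable arc. By the box property, this arc shares their last $l+m$ letters, and we pull it back. In particular $W_j\subseteq\Omega$. Similarly $\xi_{i0}$ and $\xi_{i1}$ are joined in $\Omega$ by an arc of unstable manifold. The four arcs bound a quadrilateral $\Omega'\subseteq\Omega$.

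The form $\alpha=\sin\phi\,\mathrm dr$ satisfies $T^*\alpha-\alpha=\pm\mathrm d\tau$. Sum this identity over non-negative times along the stable arcs, and over negative times along the unstable arcs. We obtain the classical formula
\[
|\partial_p\ell(\omega)-\partial_p\ell(\omega')|=\Big|\int_{\partial\Omega'}\alpha\Big|=\int_{\Omega'}\cos\phi\,\mathrm dr\,\mathrm d\phi.
\]
This proves the upper bound.

For iii, recall that $\pi$ is continuous and injective on the compact set $Y_m$. So two elements of $Y_m$ that differ in $[-B,B]$ have images at distance at least $c$. Hence $|\xi_{0j}-\xi_{1j}|\ge c$ and $|T^N\xi_{00}-T^N\xi_{01}|\ge c$. The unstable sides of $\Omega'$ and the arcs $T^NW_j$ have length $O(\Lambda^{-N})$, and stable curves have bounded slopes. Thus, for $N$ large, there is an interval of values of $r$, of length at least $c'$, above which the slice of $\Omega'$ joins $W_0$ to $W_1$. The image of such a slice under $T^N$ has length at least $c/2$. By \eqref{vertical}, the slice has length at least $C^{-1}e^{-U_{pq}}$.
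\end{proof}

Let $\E$ be the expectation for the probability measure on $\{0,1\}^k$ proportional to $e^H$. The next lemma is a discrete form of the argument of \cite{Do}. The gain is available only at some of the steps, and which ones depends on $\omega$; compare \cite{TZ}.

\begin{lm}\label{dolgopyat}
If $b_0$ and $C_*$ are large enough, then $|\E\,e^{-ib\ell}|\le e^{-cn}$.
\end{lm}

\begin{proof}
Let $D$ be a large integer, and set $R=\frac12DB\log\Lambda$ and $V=\log(C_0|b|)$. We require $R\ge3C_0$, and will fix $D$ below. Choose an integer $D'>C_0$ with $\kappa^{D'}\le e^{-2R}/C_0$. In this proof $p$ denotes a multiple of $D$, so $u_p-u_{p-D}\ge2R$ for $p>D$.

Let $q(p)$ be the first $q>p$ such that $U_{pq}\ge V$, or $\infty$ if there is none. Call $p$ \emph{resonant} for $\omega$ if $q=q(p)$ is finite, $q\ge p+D'$ and $g_q\le R$. These notions depend only on the coordinates in $]p,q(p)[$. Lemma \ref{phase} gives $q(p-D)\le q(p)$. If $p$ is resonant and $q=q(p)$, it also gives
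\begin{equation}\label{resonant}
q(p-D)<q,\qquad e^{-2R}/C_0\le|b|e^{-U_{pq}}\le1/C_0.
\end{equation}

\emph{For every $\omega$, at least $n/(10BD)$ values of $p$ are resonant.} There are $\lfloor k/D\rfloor\ge n/(4BD)-1$ values of $p$. At most $V+C_0+1$ of them have $q(p)=\infty$. Since $u_k-u_1\le Cn$, at most $CD'n/(V-C_0)$ have $q(p)<p+D'$. Each of these two numbers is below $n/(50BD)$ if $C_*$ and $b_0$ are large.

If $q(p)=q$, then $u_p$ lies in an interval of length $g_q+3C_0$ that depends only on $q$ and $\omega$. When $g_q>R$, this leaves at most $2g_q/R$ values of $p$. By Lemmas \ref{sites} and \ref{phase}, the gaps larger than $R$ have sum at most $2\epsilon_0n$. So they account for at most $4\epsilon_0n/R=2n/(25BD)$ values of $p$. The claim follows.

\emph{The induction.} Let $\E_p$ be the conditional expectation given $\omega_{>p}$. Let $\ell_p$ be the function $\ell$ with its first $p$ coordinates set to $0$. Define
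\[
f_p=\E_p\,e^{-ib(\ell-\ell_p)},\qquad\text{so that}\quad f_0=1,\quad f_p=\E_p\big(e^{i\Psi_p}f_{p-D}\big),\quad\Psi_p=b(\ell_p-\ell_{p-D}).
\]
For each resonant $p$ we shall choose a value $v_p\in\{0,1\}$ that depends only on the coordinates in $]p,q(p)[$. Let $\chi_p=1-c_1$ if $p$ is resonant and $\omega_{q(p)}=v_p$, and $\chi_p=1$ otherwise. Here $0<c_1\le1/2$ is a small constant. Set
\[
h_p=\Big(\E_p\prod_{p'\le p}\chi_{p'}\Big)^{1/2}=\big(\chi_p\,\E_ph_{p-D}^2\big)^{1/2},\qquad\delta_{pq}=|b|e^{-U_{pq}}+\kappa^{q-p}.
\]
Note that $\delta_{p-D,q}\le\eta\delta_{pq}$, where $\eta=\max(e^{2C_0-2R},\kappa^D)$ tends to $0$ as $D\to\infty$. We prove by induction that $|f_p|\le h_p$ and that
\begin{equation}\label{lipschitz}
|f_p(\omega)-f_p(\omega')|\le K\delta_{pq}h_p(\omega)\quad\text{if $\omega,\omega'$ agree on $]p,q[$ and $q>q(p)$},
\end{equation}
with $K$ independent of $D$. For $p=0$ we have $f_0=h_0=1$, and no condition on $q$ is needed.

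Suppose that $\omega,\omega'$ agree on $]p,q[$, and sum Lemma \ref{phase}.ii over the first $p$ coordinates. We find that the conditional laws of $\omega_{\le p}$ given $\omega_{>p}$ and given $\omega'_{>p}$ differ by a factor $\exp O(\kappa^{q-p})$, and that $\Psi_p$ changes by $O(\delta_{pq})$. If also $q>q(p-D)$, the factors $\chi_{p'}$ with $p'\le p-D$ do not change, so $h_{p-D}$ changes by a bounded factor. None of these constants depends on $D$. In the situation of \eqref{lipschitz}, the induction hypothesis thus gives
\[
|f_p(\omega)-f_p(\omega')|\le(K\eta+C_1)\delta_{pq}\,\E_ph_{p-D}(\omega)\le2(K\eta+C_1)\delta_{pq}h_p(\omega).
\]
We may assume $C_1\ge1$. Take $K=4C_1$ and fix $D$ so that $\eta\le1/(64KC_0)$. This proves \eqref{lipschitz}, whatever the choice of $v_p$.

\emph{The gain.} By the Cauchy--Schwarz inequality, $|f_p|^2\le\E_ph_{p-D}^2$. Let $p$ be resonant, and fix the coordinates in $]p,q[$, where $q=q(p)$. We must find a value $v_p$ of $\omega_q$ for which $|f_p|^2\le(1-c_1)\E_ph_{p-D}^2$, whatever the later coordinates. If there is none, this inequality fails at two points $\omega,\omega'$ with $\omega_q\neq\omega'_q$.

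Let $\alpha$ be the value of the block of coordinates $]p-D,p]$ that maximizes $h_{p-D}(\cdot,\omega_{>p})$, and let $h$ be the maximum. Let $\tilde\alpha$ be $\alpha$ with its last coordinate flipped. Denote by $y,\tilde y$ the values of $f_{p-D}$ at $(\alpha,\omega_{>p})$ and $(\tilde\alpha,\omega_{>p})$, and by $y',\tilde y'$ the corresponding values for $\omega'$. We have
\[
\E_ph_{p-D}^2-|f_p|^2=\E_p\big(h_{p-D}^2-|f_{p-D}|^2\big)+\E_p\big|e^{i\Psi_p}f_{p-D}-f_p\big|^2.
\]
At both $\omega$ and $\omega'$ the left-hand side is at most $Cc_1h^2$. By Lemma \ref{phase}.i, each value of the block has conditional probability bounded below in terms of $D$. Hence, for $c_1$ small,
\[
|\tilde y|\ge h/4,\qquad|y-e^{i\vartheta}\tilde y|+|y'-e^{i\vartheta'}\tilde y'|\le C_D\sqrt{c_1}\,h,
\]
where $\vartheta$ and $\vartheta'$ are the changes of $\Psi_p$ from $\alpha$ to $\tilde\alpha$. By \eqref{resonant}, we may apply \eqref{lipschitz} at step $p-D$. It bounds $|y-y'|$ and $|\tilde y-\tilde y'|$ by $K\eta\delta_{pq}h$. Therefore
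\[
\tfrac14|e^{i\vartheta}-e^{i\vartheta'}|\le2K\eta\delta_{pq}+C_D\sqrt{c_1}.
\]
Put $\zeta=|b|e^{-U_{pq}}$. By Lemma \ref{phase} and \eqref{resonant}, we have $\zeta/C_0\le|\vartheta-\vartheta'|\le1$ and $\delta_{pq}\le2\zeta$. We get $\zeta/(16C_0)\le C_D\sqrt{c_1}$. Since $\zeta\ge e^{-2R}/C_0$, this is false if $c_1$ is small. The induction is complete.

\emph{Conclusion.} Taking the last $p$, we obtain $|\E\,e^{-ib\ell}|^2\le\E\prod_p\chi_p$. Now reveal the coordinates from left to right. By \eqref{resonant}, distinct resonant $p$ have distinct $q(p)$. Whether $q=q(p)$ for a resonant $p$, and if so the value $v_p$, is known before $\omega_q$ is revealed. By Lemma \ref{phase}.i, we then have $\omega_q=v_p$ with conditional probability at least $c_2=(1+e^{C_0})^{-1}$. So the product of the $\chi_p/(1-c_1c_2)$ over resonant $p$ has expectation at most $1$. With the first step, this gives $\E\prod\chi_p\le(1-c_1c_2)^{n/(10BD)}$.
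\end{proof}

\begin{proof}[Proof of Proposition \ref{high}]
Assume that $f$ and $g$ have norm $1$. The cubes that contain no point as in Lemma \ref{sites} have total measure at most $Ce^{-cn}$. Consider any other cube. Its sites are at distance at least $n/3$ from the times $0$, $n$ and $n'$. So $f\cdot g\circ\sigma^n$ is constant on it up to $O(\theta^{n/3})$. By \eqref{dist}, the value of $G^{(n')}e^{-s\tau_n}$ at the periodic point labelled $\omega$ is its value at $x$ multiplied by
\[
\exp\big(H(\omega)-ib\ell(\omega)+O(|b|\theta^{n/6})\big).
\]
Apply Lemma \ref{dolgopyat} and sum over the cubes. Since $Z_{n'}(G)$ is bounded, the integral is at most $Ce^{n\tau_{\max}|\Re s|}(e^{-cn}+|b|\theta^{n/6})$. It remains to take $\epsilon$ small.
\end{proof}

\section{The zero-free strip and its consequences}\label{s6}

We can now state the main result. For a primitive regular closed orbit $c$, let $G(c)$ be the product of $G$ over one period. Let $\Phi_L$ be the billiard flow at time $L$.

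\begin{thm}\label{main}
Consider any finite horizon Sinai billiard. Let $G=J^{-t}e^\psi$, with $t>0$ and $\psi\in\cC_\theta$ real, and suppose that $\lambda_\infty(G)<\lambda(G)=1$. Let $\nu$ be the flow-invariant probability measure obtained by suspending the equilibrium state $\mu$ of $G$. There is $\epsilon>0$ such that:
\begin{enumerate}[label=\roman*.]
\item the product $\cD(s)=\prod_c(1-G(c)e^{-s\ell(c)})$ extends holomorphically from $\Re s>0$ to $\Re s>-\epsilon$, where its only zero is a simple zero at $0$;
\item for some constant $L_0$, we have $\sum_{\ell(c)\le L}\ell(c)G(c)=L+L_0+O(e^{-\epsilon L})$;
\item for every $\alpha\in\left]0,1\right]$ there are $C,\epsilon'>0$ such that, for all $\alpha$-H\"older functions $F_1,F_2$ on the unit tangent bundle of the table and all $L\ge0$,
\[
\Big|\int F_1\cdot F_2\circ\Phi_L\,\mathrm d\nu-\int F_1\,\mathrm d\nu\int F_2\,\mathrm d\nu\Big|\le Ce^{-\epsilon'L}\|F_1\|_{\cC^\alpha}\|F_2\|_{\cC^\alpha}.
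\]
\end{enumerate}
\end{thm}

\begin{proof}
We decrease $\epsilon$ several times. We have $\cD(s)=d(1,Ge^{-s\tau})$, which is holomorphic for $\Re s>-\epsilon$ by Corollary \ref{holo}. Proposition \ref{high} with $n=n'$ and $f=g=1$ gives
\begin{equation}\label{Zbound}
|Z_n(Ge^{-s\tau})|\le C|\Im s|e^{-\epsilon n}\qquad(|\Re s|\le\epsilon,\ |\Im s|\ge b_0).
\end{equation}
So $\cD$ has no zero in this region, and $\log\cD=O(|\Im s|)$ there.

Suppose that $\cD(ib)=0$ with $b$ real and non-zero. Then $Z_n(Ge^{-ib\tau})=\sum\omega_i^n+o(1)$, where the $\omega_i$ have modulus $1$ and one of them equals $1$. The modulus of this sequence is at most $Z_n(G)$, which tends to $1$. Taking mean squares shows that there is only one $\omega_i$. So $\int e^{-ib\tau_n}\mathrm d\mu_n\to1$, that is, $e^{-ib\tau_n}\to1$ in $\mu_n$-measure. The same then holds for every integer multiple of $b$, contrary to \eqref{Zbound}. The zero at $0$ is simple, because \eqref{average} gives $\cD'(0)=-\mu(\tau)\partial_zd(1,G)\neq0$. By compactness of the remaining range of $\Im s$, i follows.

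For ii, write $\cD'/\cD=\sum_c\sum_{k\ge1}\ell(c)G(c)^ke^{-sk\ell(c)}$. Since $\lambda_\infty(G)<1$, the terms with $k\ge2$ converge absolutely for $\Re s\ge-\epsilon$. So $\sum_c\ell(c)G(c)e^{-s\ell(c)}-1/s$ is holomorphic there, and it is $O(1+|\Im s|)$ by Cauchy's estimate. Let $\Sigma(L)$ be the sum in ii, and let $\varrho_\delta$ be a smooth non-negative mollifier supported in $[-\delta,\delta]$. Laplace inversion and a shift of the contour to $\Re s=-\epsilon$ give
\[
\Sigma*\varrho_\delta(L)=L+L_0+O(\delta)+O(\delta^{-2}e^{-\epsilon L}).
\]
As $\Sigma$ is non-decreasing, ii follows by taking $\delta=e^{-\epsilon L/3}$.

For iii, enlarge $\theta$ so that $\theta\ge\Lambda^{-\alpha}$. Write $F_i(x,u)$ for the value of $F_i$ at time $u$ of the flight coded by $x$. The functions
\[
f_s(x)=\int_0^{\tau(x)}e^{su}F_1(x,u)\,\mathrm du,\qquad g_s(x)=\int_0^{\tau(x)}e^{-su}F_2(x,u)\,\mathrm du
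\]
are bounded in $\cC_\theta$ for $|\Re s|\le1$. By scaling we assume that their norms are at most $1$. For $\Re s>0$, the Laplace transform of $\Gamma(L)=\int F_1\cdot F_2\circ\Phi_L\,\mathrm d\nu$ is
\[
\frac1{\mu(\tau)}\sum_{n\ge1}I_n(s),\qquad I_n(s)=\int f_s\cdot g_s\circ\sigma^n\,e^{-s\tau_n}\,\mathrm d\mu,
\]
plus an entire function that is bounded on vertical strips. For $|\Im s|\ge b_0$ and $|\Re s|\le\epsilon$, the series converges and is $O(|\Im s|)$, by Proposition \ref{high} with $n'\to\infty$.

For $|\Im s|\le b_0+1$, we apply \eqref{expansion} with period $n'$ and with $\rho<1$. The weights are $Ge^{-s\tau}$ at times $0\le j<n$ and $G$ at times $n\le j<n'$, with an extra factor $f_s$ at time $0$ and $g_s$ at time $n$. Single out the clusters that contain $0$ and $n$, and let $n'\to\infty$. By Proposition \ref{simple},
\begin{equation}\label{twopoint}
I_n(s)=\sum\tr\big(\bB_{ij}\,\bR_{n-j-i'}(s)\,\bB'_{i'j'}\,\Pi\big)+O(\rho^n).
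\end{equation}
Here $\bB_{ij}=O(\rho^{i+j})$ is the matrix of the interval $[-i,j[\ \ni0$, and $\bB'_{i'j'}=O(\rho^{i'+j'})$ is that of $[n-i',n+j'[\ \ni n$. They do not depend on $n$, and the sum is restricted by $j+i'\le n$. The matrices $\bR_l(s)$ and $\bK_s$ are those of the weight $Ge^{-s\tau}$. The remainder comes from the clusters that contain all of $[0,n]$, and it is holomorphic in $s$. Summing over $n$ gives
\[
\tr\big(\bB(1-\bK_s(1))^{-1}\bB'\Pi\big),\qquad\bB=\sum\bB_{ij},\quad\bB'=\sum\bB'_{i'j'},
\]
plus a function holomorphic for $|\Re s|\le\epsilon$.

By i and Corollary \ref{holo}, the Laplace transform of $\Gamma$ thus extends to $\Re s\ge-\epsilon$, with at most a simple pole at $0$ and with growth $O(|\Im s|)$. Hence $\Gamma*\varrho_\delta(L)=\Gamma_\infty+O(\delta^{-3}e^{-\epsilon L})$ for a constant $\Gamma_\infty$. The set of points that collide within time $\delta$ has measure $O(\delta)$, so $\Gamma$ is $\alpha$-H\"older. Taking $\delta=e^{-\epsilon L/4}$, we find that $\Gamma(L)\to\Gamma_\infty$ exponentially fast. By ergodicity, $\Gamma_\infty$ is the product of the means.
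\end{proof}

\begin{cor}\label{geometric}
For every finite horizon Sinai billiard there is $t_0>1$ such that statements i, ii and iii of the introduction hold for all $t\in\left]0,t_0\right[$.
\end{cor}

\begin{proof}
Let $p(t)$ be the unique real number such that $G_t=J^{-t}e^{-p(t)\tau}$ satisfies $\lambda(G_t)=1$. It is a convex, hence continuous, function of $t>0$. Pesin's formula for Liouville measure and the variational principle give $p(1)\ge0$, and $p(t)>0$ for $t<1$. So $\sup G_t<1$ for $0<t<t_0$, with some $t_0>1$, and Theorem \ref{main} applies to $G_t$.

By Corollary \ref{equilibrium} and Abramov's formula, $p(t)=P(t)$, and the supremum that defines $P(t)$ is attained only at the measure $\nu$ of Theorem \ref{main}. Baladi and Demers proved that Liouville measure is the unique equilibrium state of the collision map for minus the logarithm of the unstable Jacobian \cite{BD2}. Thus $P(1)=0$ and $\nu_1$ is Liouville measure. The formula with $\li$ follows from Theorem \ref{main}.ii by partial summation.
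\end{proof}

We return to the formulae of \cite{PV,Je}.

\begin{cor}\label{response}
Let $G$ be a hyperbolic weight and let $f,g\in\cC_\theta$ be real. The function $d(z,Ge^{uf+vg})$ is holomorphic for small $u,v$ and for $z$ in a disc of radius larger than $1$. In particular, its Taylor series in $z$ and those of its derivatives converge exponentially fast at $z=1$. Let $z(u,v)$ be its zero near $1$, and let $\mu^v$ be the equilibrium state of $Ge^{vg}$. Then
\[
\frac{\mathrm d}{\mathrm dv}\Big|_{v=0}\int f\,\mathrm d\mu^v=-\partial_u\partial_v\log z(0,0)=\sum_{n\in\Z}\big(\mu(f\cdot g\circ\sigma^n)-\mu(f)\mu(g)\big).
\]
\end{cor}

\begin{proof}
Everything but the last equality follows from Corollaries \ref{holo} and \ref{equilibrium}. The decomposition that led to \eqref{twopoint}, with $s=0$ and $n'$ finite, gives
\[
\mu_{n'}(f\cdot g\circ\sigma^n)=\tr(\bB\Pi\bB'\Pi)+O\big(e^{-c\min(n,n'-n)}\big).
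\]
As $\Pi$ has rank one, the trace equals $\tr(\bB\Pi)\tr(\bB'\Pi)$. This is $\mu(f)\mu(g)$, by the same decomposition with one insertion. Now differentiate $\log Z_{n'}(Ge^{uf+vg})=-n'\log z(u,v)+O(e^{-cn'})$ in $u$ and $v$, divide by $n'$, and let $n'\to\infty$.
\end{proof}

\begin{rmq}
Take $G=1/J$, and let $f,g$ be coordinates of the displacement during one flight. The last sum is then the Green--Kubo formula for the covariance matrix of the periodic Lorentz gas. So the cycle expansion proposed in \cite{CEG} converges exponentially fast for every finite horizon table.
\end{rmq}

\section{The unweighted count}\label{s7}

Let $N(L)$ be the number of primitive regular closed orbits of length at most $L$. Let $Q_0$ be a $\cC^\infty$ finite horizon table with a closed orbit $c_0$ that has exactly one tangency, at a point $q_0$, and an odd number of other collisions. Such tables exist. Indeed, Proposition \ref{simple} gives on any table a regular closed orbit of odd period. Such an orbit does not retrace itself, so we can add a small disc that touches it once.

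Let $\mathcal Q$ be a small $\cC^\infty$ neighbourhood of $Q_0$ among the tables that coincide with $Q_0$ on fixed short arcs around the collision points of $c_0$, including $q_0$. It is a Baire space.

\begin{thm}\label{counter}
For a residual set of tables in $\mathcal Q$, there are no $h,\epsilon>0$ such that $N(L)=\li(e^{hL})+O(e^{(h-\epsilon)L})$.
\end{thm}

The proof uses the fact that $D$ consecutive nearly tangential reflections along $c_0$ produce an expansion that is doubly exponential in $D$. This was used in \cite{CDLZ} to construct non-adapted measures. Here it makes the lengths of consecutive excursions almost exactly additive.

\begin{proof}
\emph{Step 1: horseshoes.} Define $h=h(Q)$ by $\lambda(e^{-h\tau})=1$. Liouville measure has positive entropy, so $h>0$ and $e^{-h\tau}$ is a hyperbolic weight with $t=0$. The exponential growth rate of $N$ is at most $h$.

Let $0<\delta<h$. By Proposition \ref{simple} there are $m$ and $c$ such that, for every large $n$, some cylinder $U$ on $[-m,m]$ satisfies $\mu_n(U\cap Y_m)\ge c$. Call the elements of $\Per_n\cap U\cap Y_m$ \emph{loops}. By Lemma \ref{glue} they can be concatenated freely, and a loop $x$ contributes at most $\tau_n(x)+C_1$ to the length. Fix $n$ so large that
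\begin{equation}\label{loops}
\sum_{\text{loops}}e^{-(h-\delta)(\tau_n(x)+C_1)}\ge3.
\end{equation}
The concatenations and their shifts form a horseshoe $K$ that stays away from tangencies and marked points. It persists under small perturbations of the table. Hence $h(Q)$ is the growth rate of $N$, and it is lower semicontinuous in $Q$. Its points of continuity are therefore dense in $\mathcal Q$.

Fix such a point $Q_1$, with marked points outside the fixed arcs, and let $h=h(Q_1)$. We shall find tables arbitrarily close to $Q_1$ such that, for some $L>1/\delta$,
\begin{equation}\label{multiplicity}
\#\{c:|\ell(c)-L|<e^{-L}\}\ge e^{(h-2\delta)L}.
\end{equation}
This condition is open, and $h(Q)<h+\delta$ near $Q_1$. It follows that a residual set of tables satisfies \eqref{multiplicity} with exponent $h(Q)-3\delta$, for a sequence $\delta\to0$. An exponential error term would bound the left-hand side by $O(e^{(h(Q)-\min(\epsilon,1))L})$. So \eqref{multiplicity} implies the theorem.

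\emph{Step 2: cascades.} Describe the oriented lines near $c_0$ at $q_0$ by their offset $y$ and their slope, both counted positively towards the scatterer. The map from an outgoing line to the next incoming line is smooth. The entries of its derivative are negative, because the number of reflections is odd.

Suppose that a line leaves with slope $-\alpha$ and with $y=O(\alpha^2)$, where $\alpha>0$ is small. It returns with $y\asymp\alpha$ and slope $O(\alpha)$. It therefore hits the scatterer, and leaves with slope $-\alpha'$ and $y=O(\alpha'^2)$, where $\alpha'\asymp\sqrt\alpha$. For small $\alpha$, the constants in this conclusion do not depend on the constant in the hypothesis. So a ray issued from $q_0$ with slope $-\alpha_0$ is reflected near $q_0$ with successive slopes $-\alpha_j$, as long as these remain small, and
\[
\log\alpha_0=2^D(\log\alpha_D+O(1)).
\]

Fix a small $\eta>0$ and put $\epsilon_D=\eta^{2^D}$. The rays with $\alpha_D\in[\eta,2\eta]$ satisfy $\epsilon_D^{1.1}\le\alpha_0\le\epsilon_D^{0.9}$. At their next collision they form an unstable curve $W_D$ whose length is bounded below. The slopes of these curves are equicontinuous, since they are determined by the last $j$ collisions up to an error exponentially small in $j$. So along a subsequence, $W_D$ converges in $\cC^1$ to an unstable curve $W$. Reversing time, we get stable curves $W'_D\to W'$ whose orbits end at $q_0$ after a cascade along $c_0$.

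\emph{Step 3: a point visited once.} By (B3), choose a regular orbit segment from a local unstable manifold of $K$ to $W'$. Choose an arc $I$ near a marked point, at positive distance from the fixed arcs and from the collision points of this segment and of $K$. We need a regular orbit segment from $W$ to a local stable manifold of $K$ that visits some point of $I$ exactly once.

Along a dispersing front, the collisions at times $i<j$ satisfy
\[
\cos\phi_j\,|\mathrm dr_j|\ge(\Lambda-1)\Lambda^{j-i-1}|\mathrm dr_i|.
\]
So $|\mathrm dr_j|>|\mathrm dr_i|$ if $\cos\phi_j<\Lambda-1$, or if $j-i$ exceeds a constant $j_0$. Since $\partial_\phi(r\circ T^j)\neq0$, there is an open set above $I$ on which $\cos\phi<\Lambda-1$ and $r\circ T^j\neq r$ for $1\le j\le j_0$. By (B3), it contains an arc of some iterate of $W$. Take this as time $0$.

By (B3) again, this arc contains a Cantor set of points that reach the local stable manifolds of $K$ along one smooth branch of an iterate of $T$. For each of the finitely many times $j\neq0$ between $W$ and $K$, the equation $r_j=r_0$ has only isolated solutions. Choose a point of the Cantor set that solves none of these equations, and shrink $I$ around its collision point.

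\emph{Step 4: blocks.} Let $p=C_2D$, where $C_2$ is a large integer, and let $D$ be large in our subsequence. For each word $w$ of $p$ loops, the inclination lemma for $K$ gives a trajectory from $W_D$ to $W'_D$. It follows the entering segment, a fixed sequence of loops, the word $w$, another fixed sequence of loops, and the exiting segment. With its two cascades it forms a \emph{block}, which goes from $q_0$ to $q_0$ and has length $a_w$. The blocks keep a uniform distance from tangencies, except at the nearly tangential reflections of the cascades. By \eqref{loops}, $\sum_we^{-(h-\delta)a_w}\ge3^pe^{-CD}\ge2$ if $C_2$ is large.

Each block visits $I$ once, at a point $r_w$. These collisions lie on one unstable curve, and they separate to a fixed distance within $Cp$ iterates of bounded derivative. Hence $|r_w-r_{w'}|\ge e^{-Cp}$ for $w\neq w'$.

Around each $r_w$, push the boundary outwards by a smooth plateau function of width $e^{-C'p}$ and height $t_w\in[0,Ce^{-p^2}]$. We take $C'$ large, so that the supports are disjoint. As $p\to\infty$ this perturbation tends to $0$ in $\cC^\infty$, and its $\cC^2$ norm is $O(e^{-p^2/2})$. It does not affect the cascades. By uniform hyperbolicity, each trajectory from $W_D$ to $W'_D$ persists and moves by $O(e^{-p^2/2})$. So the block $w$ meets only its own plateau. Its length depends only on $t_w$, with derivative $-2\cos\phi\le-c$. We can thus choose the heights so that
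\[
a_w\in e^{-p^2}\Z\quad\text{for all }w.
\]

\emph{Step 5: closed orbits.} Join $k=p^3$ blocks cyclically at $q_0$, and lift to the plane. We obtain a polygon, periodic up to a translation, with vertices $x_j$ on scatterers $O_j$, unit edge directions $e_j$, and length $L\in e^{-p^2}\Z$ per period. Minimize the length over polygons with vertices $x'_j\in O_j$ and the same translation. Let the minimizer have length $L'\le L$, directions $e'_j$ and edge lengths $\tau'_j$. Summation by parts gives
\[
L'=L+\sum_j(e_{j-1}-e_j)\cdot(x'_j-x_j)+\frac12\sum_j\tau'_j|e_j-e'_j|^2.
\]
At a true reflection, the term of the first sum is non-negative by convexity. At a junction, $e_{j-1}-e_j$ has an inward normal component $\alpha\le C\epsilon_D^{0.9}$ and a tangential component $O(\alpha^2)$. By positive curvature, that term is at least $-C\alpha^3$. Hence
\[
0\le L-L'\le Ck\epsilon_D^{2.7},\qquad|e_j-e'_j|\le C\sqrt k\,\epsilon_D^{1.35}.
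\]
On the other hand, $|e_j-e_{j-1}|\ge c\epsilon_D^{1.1}$ for all $j$. So $e'_j-e'_{j-1}$ is non-zero, and its direction is close to the normal at $x_j$. By minimality, it is an outward normal to $O_j$ at $x'_j$. Thus $x'_j$ is close to $x_j$, and the law of reflection holds there without tangency. The edges meet no other scatterer, by the uniform margin of Step 4. So the minimizer is a regular closed orbit. Since $L\asymp p^4$ and $\epsilon_D$ is doubly exponentially small in $p$, we have $|L-L'|<e^{-L}$.

Fix a block $w_0$, and use the sequences of blocks in which $w_0$ occurs in first position and nowhere else. The resulting orbits are primitive and distinct, as their visits to $I$ mark the blocks. The sum of $e^{-(h-\delta)L}$ over these sequences is at least $e^{-Cp}$, while $L$ takes at most $Cp^4e^{p^2}$ values. So one value of $L$ occurs at least $e^{(h-\delta)L-2p^2}$ times. For large $p$ this gives \eqref{multiplicity}.
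\end{proof}

\end{document}
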